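\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\zkz}{\Z/k\Z}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\cI}{\mathcal{I}}

\begin{document}
\title[Scalar curvature with coefficients]{Positive scalar curvature with coefficients: \\ $\zkz$-cup products and the toral problem}
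\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove a version of the Schoen-Yau obstruction with coefficients in $\zkz$. On a closed manifold of dimension $n\le 7$ with positive scalar curvature, any $n$ classes in $H^1(M;\zkz)$ have zero product, provided $k$ has no small prime factor. In this range, this settles the toral problem for manifolds with finite abelian fundamental group. The obstruction is not seen by $K$-homology with any coefficients. It is deduced from an inequality between dimension and rank for finite covers, which rests on a Margulis lemma for scalar curvature valid in all dimensions.
\end{abstract}
\maketitle

There are two classical obstructions to positive scalar curvature. The first is the index of the Dirac operator. Its topological home is the geometric $K$-homology of Baum and Douglas \cite{BD}, and it has a well understood version with finite coefficients. Freed and Melrose \cite{FM} proved an index theorem for $\zkz$-manifolds, and Deeley \cite{Dee} showed that these singular spaces provide cycles for $K$-homology with coefficients in $\zkz$.

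The second obstruction is due to Schoen and Yau \cite{SY1}. If a closed oriented manifold of dimension $n\le7$ has positive scalar curvature, then any $n$ classes in $H^1(M;\Z)$ have zero product. It is natural to ask for the corresponding statement with coefficients. A class in $H^1(M;\zkz)$ is dual to a hypersurface with the singularities of a $\zkz$-manifold, where $k$ sheets meet along a common edge. The stability inequality for such a hypersurface is too weak for the argument of \cite{SY1}. For $k=2$ the statement is false, as $\R P^n$ shows.

For odd $k$ this question is known as the toral problem. It is the case left open in the classification of manifolds of positive scalar curvature with odd order abelian fundamental group by Botvinnik and Rosenberg \cite{BR} and by Hanke \cite{Han}. Rosenberg's conjecture \cite[Conjecture 1.2]{Ros} predicts that there is no obstruction, while Hanke \cite[Remark 1.4]{Han} raises the possibility that there is one. The torsion obstructions of Schick \cite{Sch} and of Gromov and Hanke \cite{GH} require an infinite fundamental group. The recent bound on Urysohn width \cite{OAI} says nothing by itself when that group is finite, since the whole universal cover may then be small.

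Our main result is that the obstruction exists.

\begin{thmA}
There is an integer $p_0$ with the following property. Let $M$ be a closed manifold of dimension $n\le 7$ which admits a metric of positive scalar curvature, and let $k$ have no prime factor smaller than $p_0$. Then
$$a_1\cup\dots\cup a_n=0\quad\text{for all } a_1,\dots,a_n\in H^1(M;\zkz).$$
\end{thmA}

With Hanke's existence theorem, this decides which nonspin manifolds of dimension $5$, $6$ or $7$ have positive scalar curvature when the fundamental group is abelian of such an order (see Corollary \ref{classify}). The obstruction can be nonzero on a manifold whose Baum-Douglas cycle is trivial (see Example \ref{torus}).

Theorem A follows from a statement about arbitrary finite covers. For a finite group $G$, let $\rk G$ be the largest $r$ such that some subgroup of $G$ maps onto $(\Z/p\Z)^r$ for some prime $p\ge p_0$.

\begin{thmB}
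Let $M$ be as in Theorem A and let $\tilde M\to M$ be a regular cover with finite group $G$. Then there is an equivariant map from $\tilde M$ to a simplicial $G$-complex of dimension at most $n-2$ in which every simplex $\sigma$ satisfies
$$\dim\sigma+\rk G_\sigma\le n-1.$$
\end{thmB}

We describe the proof and its sources. We enlarge the metric as far as possible without lowering Perelman's eigenvalue \cite{Per}. At an approximate maximum, in the sense of Ekeland \cite{Eke}, the Bakry-\'Emery Ricci curvature is almost nonnegative in the integral sense. In this situation we show that $(\Z/p\Z)^n$ cannot act by short displacements. The model for this step is the Margulis lemma of Kapovitch and Wilking \cite{KW}, which requires a pointwise bound on the unweighted Ricci curvature. We use instead the semigroup inequalities of \cite{BGL}, applied point by point as in \cite{Bam}. Next, the graph identity of Schoen and Yau \cite{SY2} turns integral information into information about distances. The quantity $R-\alpha|d\Phi|^2$ used there comes from the coupled Ricci flows of List and M\"uller (see \cite{Mul}). Finally, we induct on the dimension by cutting along Gromov's $\mu$-bubbles \cite{Gro}. This follows the pattern of Papasoglu's argument \cite{Pap} and of the union theorem in \cite{BDr}.

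Section 1 contains the deformations by graphs. Section 2 treats almost nonnegative Ricci curvature, and Section 3 proves the Margulis lemma (Theorem \ref{margulis}). These sections have no restriction on the dimension. Theorems A and B are proved in Section 4, where $n\le7$ is used for the regularity of $\mu$-bubbles. We do not compute $p_0$.

Throughout, $X$ is a closed smooth manifold of dimension $m$. Manifolds and covers need not be connected. The letters $c$ and $C$ denote positive constants which may change from line to line. For a map $\Phi$ into $\R^N$, the norm $|d\Phi|$ is the Hilbert-Schmidt norm, so $|d\Phi|^2\le mK^2$ if $\Phi$ is $K$-Lipschitz. No constant depends on the dimension of such a target.

\section{Preliminaries}
\subsection{Weighted curvature and enlargements}
Let $g$ be a metric on $X$ with scalar curvature $R_g$ and let $\mu=e^{-f}d\mathrm{vol}_g$. We write $\dv$ for the divergence with respect to $\mu$ and $\Delta=\dv\nabla$. Put
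$$\Ric_\mu=\Ric_g+\nabla^2f,\qquad R_\mu(g)=R_g+2\Delta_gf-|\nabla f|^2 .$$
Let $\lambda(g)$ be the lowest eigenvalue of $-4\Delta_g+R_g$. Then $\lambda(g)\ge\min R_\mu(g)$, with equality when $e^{-f/2}$ is a ground state on each component. If $\mu$ is fixed, the derivative of $\int R_\mu(g)\,d\mu$ in the direction $h$ is $-\int\langle\Ric_\mu,h\rangle\,d\mu$ (see \cite{Per}). For vector fields $Y$ and $Y'$ we have Bochner's formula
\begin{equation}\label{bochner}
\int\dv Y\,\dv Y'\,d\mu=\int\big(\tr(\nabla Y\circ\nabla Y')+\Ric_\mu(Y,Y')\big)\,d\mu .
\end{equation}

\begin{define}
Let $g_t\ge g$ be a piecewise smooth path of metrics from $g$ to $g'$. We call $g'$ an {\it enlargement of $g$ with loss $\eta$} if $\lambda(g_t)\ge\lambda(g)-\eta$ for all $t$. For fixed $\mu$ and a function $q$, we say that $g'$ is {\it obtained at cost $q$} if $R_\mu(g_t)\ge R_\mu(g)-q$ for all $t$.
\end{define}

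\subsection{Graphs}
Given smooth functions $u$ and $\omega>0$, put
$$\hat g=g+\omega^2du^2,\qquad \zeta=\omega(1+\omega^2|\nabla u|^2)^{-1/2},\qquad Z=\zeta\nabla u,\qquad H=\dv Z .$$
Note that $|Z|_g=|\omega\,du|_{\hat g}<1$ and $Z(u)\ge|Z|^2/\omega$. We take $\omega=1$ unless stated otherwise.

\begin{lemma}\label{graph}
There is an absolute constant $C$ such that
$$R_\mu(\hat g)\ge R_\mu(g)+H^2+2Z(H)-C|Z|^2|\nabla\log\omega|^2 .$$
If $\mathcal H(x,t)$ is smooth and $\partial_t\mathcal H\ge c>0$, then $\dv Z=\mathcal H(x,u)$ has a unique smooth solution, which depends smoothly on the data. The same holds if $\mathcal H$ is defined only between two smooth graphs and tends to $\pm\infty$ at them.
\end{lemma}
\begin{proof}
Give $X\times\R$ the metric $g+\omega^2dt^2$ and the measure $\mu\times dt$. Its weighted scalar curvature is $R_\mu(g)-|\nabla\log\omega|^2$. The graph of $u$ has metric $\hat g$ and weighted mean curvature $H$. Let $A$ be its second fundamental form and $r$ the ambient weighted Ricci curvature in the normal direction. By the Gauss equation, the weighted scalar curvature of the graph is the ambient one plus $H^2-|A|^2-2r$. The function $\zeta$ is the normal component of the Killing field $\partial_t$, so the weighted Laplacian $\hat\Delta$ of the graph satisfies
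\begin{equation}\label{jacobi}
\hat\Delta\zeta=-(|A|^2+r+Z(H))\,\zeta .
\end{equation}
Multiplying the induced measure by $\zeta$ gives $\mu$, and adds $-2\hat\Delta\zeta/\zeta+|d\log\zeta|_{\hat g}^2$ to the weighted scalar curvature. Hence
$$R_\mu(\hat g)=R_\mu(g)+H^2+2Z(H)+|A|^2+|d\log\zeta|^2_{\hat g}-|\nabla\log\omega|^2 .$$
This proves the inequality where $|Z|\ge1/2$. Where $|Z|\le1/2$, differentiating the normal component of $\partial_t$ gives
$$|d\log\zeta-d\log\omega|_{\hat g}\le2|Z||A|+2|Z|^2|\nabla\log\omega| .$$
Since $|d\log\omega|_{\hat g}^2\ge(1-|Z|^2)|\nabla\log\omega|^2$, the inequality follows there too.

For existence, apply the continuity method to $(1-s)t+s\mathcal H(x,t)$. The maximum principle bounds $u$ and makes the linearization invertible. At a minimum of $\zeta$, Equation \ref{jacobi} bounds $Z(H)$ from above. This bounds $Z(u)$ at that point, and hence $|\nabla u|$ everywhere. The remaining estimates are standard (see \cite{GT}). In the last case, graphs close to the two given ones are barriers, and we modify $\mathcal H$ beyond them.
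\end{proof}

In each application, the equation involves a given map $\Phi$ and has the solution $u=0$ when $\Phi=0$. Replacing $\Phi$ by $t\Phi$, for $0\le t\le1$, provides the required path of metrics.

\begin{lemma}\label{halve}
Let $\Phi:X\to\R^N$ be smooth and $K$-Lipschitz, and let $\alpha\ge4(18m+64)\delta^{-2}$. At cost $\alpha|d\Phi|^2$ one obtains a metric $g'$ and a map $\Phi'$, which is $K/2$-Lipschitz for $g'$, such that $|\Phi'-\Phi|\le\delta$ and
$$R_\mu(g')-\alpha|d\Phi'|_{g'}^2\ge R_\mu(g)-\alpha|d\Phi|_g^2 .$$
\end{lemma}
\begin{proof}
Write $\Phi=(\phi_j)$, $K'=K/2$, $g_0=g$ and $b(s)=(1-s/\delta^2)^{-2}$. For $j=1,\dots,N$, solve for $u_j$ in the metric $g_{j-1}$ the equation
$$H_j=\alpha K'v_j\,b(s_j),\quad\text{where } v_j=K'u_j-\phi_j\text{ and } s_j=\textstyle\sum_{i\le j}v_i^2<\delta^2 ,$$
and put $g_j=g_{j-1}+du_j^2$. Let $g'=g_N$ and $\Phi'=K'(u_j)$. This map is $K'$-Lipschitz for $g'$.

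Fix $j$. Let $z=|Z_j|_{g_{j-1}}$ and $a=|d\phi_j|_g$. Evaluate $b$ and $b'$ at $s_j$ and put $B=b+2v_j^2b'$. We have
$$2K'Z_j(v_j)\ge K'^2z^2-a^2,\qquad |Z_j(s_{j-1})|\le4K\sqrt{s_j}\,z,\qquad s_jb'^2\le4\delta^{-2}b^2(b-1).$$
Therefore
\begin{align*}
2Z_j(H_j)&\ge\alpha B(K'^2z^2-a^2)-8\alpha K'K|v_j|b'\sqrt{s_j}\,z\\
&\ge\alpha(K'^2z^2-a^2)-\alpha(B-1)a^2-64\alpha K^2\delta^{-2}v_j^2b^2 .
\end{align*}
Let $E=\sum_jv_j^2b(s_j)^2$ and $x=s_N/\delta^2$. Then $E\ge\int_0^{s_N}b^2\ge\delta^2x(1-x)^{-3}/3$, so $B-1\le6x(1-x)^{-3}\le18E/\delta^2$. Also $z\ge|du_j|_{g'}$. Summing the inequalities of Lemma \ref{graph} gives
$$R_\mu(g')-R_\mu(g)\ge\alpha\big(|d\Phi'|^2_{g'}-|d\Phi|^2_g\big)+E\big(\alpha^2K'^2-\alpha K^2(18m+64)\delta^{-2}\big).$$
The last term is nonnegative.
\end{proof}

\begin{cor}\label{stretch}
Let $\Phi$ be smooth and $K$-Lipschitz, and let $\delta,\eta>0$. For every $K'>0$ there are a metric $g'$ and a map $\Phi'$, which is $K'$-Lipschitz for $g'$, with $|\Phi'-\Phi|\le\delta$. The cost can be taken to be either $C_mK^2/\delta^2$ or $\alpha|d\Phi|^2+\eta$, where $\alpha$ depends only on $m$, $K$, $\delta$ and $\eta$.
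\end{cor}
\begin{proof}
Let $\alpha_j=Cj^4/\delta^2$ and fix $J\ge0$. Apply Lemma \ref{halve} repeatedly, using $\delta/(2j^2)$ and $\max(\alpha_j,\alpha_J)$ at step $j$. The total cost is at most $\alpha_J|d\Phi|^2+mK^2\sum_{j>J}4^{1-j}\alpha_j$. Take $J=0$ or $J$ large.
\end{proof}

The next lemma is local and requires no Lipschitz bound on $\Phi$.

\begin{lemma}\label{local}
Let $B\subset X$ be open, $\Phi:B\to\R^N$ smooth, and $\omega_0:B\to[0,1]$ smooth with compact support. Suppose that $\alpha K^2\ge C\sup|\nabla\omega_0|^2$. For every $\eta>0$ one obtains, at cost $\alpha|d\Phi|^21_B+\eta$, a metric $g'$ and a smooth map $\Phi'$ such that on $\{\omega_0=1\}$ we have $|d\Phi'|_{g'}^2\le mK^2$ and
$$R_\mu(g')\ge R_\mu(g)-\alpha|d\Phi|^2-\eta+\tfrac14\alpha^2K^2|\Phi'-\Phi|^2 .$$
\end{lemma}
\begin{proof}
Treat the components $\phi$ of $\Phi$ one after another. Extend $\phi$ to $X$ from a neighbourhood of the support of $\omega_0$. With $\omega=\omega_0+\epsilon$, solve $H=\alpha K(Ku-\phi)/\omega$ and put $\phi'=Ku$. If $a=K|Z|/\omega$, then
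$$2Z(H)\ge\alpha(a^2-|d\phi|^2)-\tfrac12H^2-2a^2|\nabla\omega|^2/K^2 .$$
So Lemma \ref{graph} gives $R_\mu(\hat g)\ge R_\mu(g)-\alpha|d\phi|^2+H^2/2$.

On a compact set disjoint from the support of $\omega_0$ we have $Ku-\phi=O(\epsilon^2)$. Indeed, $\phi\pm(C\epsilon^2+\vartheta)$ are barriers for $Ku$ off that support, if $\vartheta\ge0$ is smooth, large near the support and zero on the compact set. After dilation by $1/\epsilon$ the equation has uniformly smooth coefficients there. The interior gradient and Schauder estimates \cite{GT} give $\nabla^j(Ku-\phi)=O(\epsilon^{2-j})$. Thus $\omega^2du^2=O(\epsilon)$ in $C^2$ on such a set. For small $\epsilon$ we may therefore cut this tensor off just outside the support of $\omega_0$, at arbitrarily small cost.
\end{proof}

\section{Almost nonnegative Ricci curvature}
In this section $V=(\Z/p\Z)^m$ acts freely on $X$. Let $\mathcal R$ be the space of real functions on $V$ with sum zero. A {\it marking} is a smooth equivariant map from $X$ to the unit sphere of $\mathcal R^N$ for some $N$. Markings exist because the action is free; we fix one, $F_0$. The negative part of a symmetric tensor $T$ is denoted by $T^-$.

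\begin{theorem}\label{ricci}
For each $m$ there is $p_0$ such that the following holds for every prime $p\ge p_0$. Let $g_0$ be an invariant metric and $b>0$. Let $g_i\ge g_0/2$ be invariant metrics and $\mu_i$ invariant smooth probability measures such that
$$\epsilon_i=\int|(\Ric_{\mu_i}-bg_0)^-|_{g_i}\,d\mu_i\to0 .$$
Then there are markings $F_i$ with $\int|dF_i|_{g_i}^2\,d\mu_i\to0$.
\end{theorem}

\subsection{The limit space}
It suffices to obtain convergence along an arbitrary nonprincipal ultrafilter, and all limits in $i$ are taken along one. Let $(\Omega,\mu)$ be the ultraproduct of the probability spaces $(X,\mu_i)$. Elements of $L^\infty(\Omega)$ are represented by uniformly bounded sequences, and integrals of uniformly integrable sequences pass to the limit. Using measurable orthonormal frames, sequences of vector fields define maps $\Omega\to\R^m$. We often omit the index $i$. The operators $P_t=e^{t\Delta}$ and $U_\tau=(1-\tau\Delta)^{-1}$ induce symmetric Markov operators on $\Omega$.

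The hypothesis controls Bochner's formula only for bounded vector fields. The next lemma removes this difficulty.

\begin{lemma}\label{approx}
Let $\phi$ be a uniformly bounded sequence and $u=U_\tau\phi$.
\begin{enumerate}
\item If $K_i\to\infty$ and $K_i^2\epsilon_i\to0$, there are vector fields $Y$ with $|Y|\le K_i$ and $\|\nabla Y\|_2$ bounded, such that $Y-\nabla u$, $\dv Y-\Delta u$ and the antisymmetric part of $\nabla Y$ tend to zero in $L^2$.
\item The sequence $|\nabla u|^2$ is uniformly integrable.
\item If $\|\nabla\phi\|_2$ is bounded, then $(|\nabla u|-U_\tau|\nabla\phi|)_+\to0$ in $L^1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $\phi$ is smooth. By Lemma \ref{graph} there is $v$ with $v-\tau\dv Z=\phi$, where $Z=\zeta\nabla v$ and $\zeta=(1+|\nabla v|^2/K^2)^{-1/2}$. The maximum principle bounds $v$, and hence $\dv Z$ and $\int\zeta|\nabla v|^2$. We have $|Z|\le K$ and $\tr(\nabla Z\circ\nabla Z)\ge\zeta^6|\nabla^2v|^2$. So Equation \ref{bochner} bounds the integral of $|\nabla^2v|^2$ over $\{|\nabla v|\le K\}$.

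Let $\vartheta$ be a cutoff function of $\log|\nabla v|/\log K$, equal to $1$ for $|\nabla v|\le K^{1/4}$ and to $0$ for $|\nabla v|\ge K^{1/2}$. Then $1-\vartheta$ and $(1+|\nabla v|)|\nabla\vartheta|$ tend to zero in $L^2$, and so does $\vartheta(\Delta v-\dv Z)$. For $Y=\vartheta\nabla v$ it follows that $\nabla(\vartheta v)-Y$ and $\vartheta v-\tau\dv Y-\phi$ tend to zero in $L^2$. Testing against $\vartheta v-u$ shows that $\vartheta v-u\to0$ in $W^{1,2}$. This proves (1).

Now let $\vartheta$ be a function of $|Y|$ which vanishes for $|Y|\le N$ and equals $1$ for $|Y|\ge2N$. Since $\mu(|Y|\ge N)\le C/N^2$, we have $\lim\int\vartheta|Y|^2=-\lim\int u\dv(\vartheta Y)\le C/N$. This proves (2).

For (3), let $0\le\psi\le1$, $\chi=U_\tau\psi$ and $y=(|Y|^2+\delta^2)^{1/2}$. Apply Equation \ref{bochner} to $Y$ and $Y'=\chi Y/y$. Up to $o(1)$, its left side is $\tau^{-1}\int\langle\nabla\phi-Y,Y'\rangle$, and its right side is at least $\int\langle\nabla Y,\nabla Y'\rangle\ge\int\langle\nabla y,\nabla\chi\rangle$. Hence
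$$\int\psi y=\int\big(\chi y+\tau\langle\nabla\chi,\nabla y\rangle\big)\le\int\psi\,U_\tau|\nabla\phi|+\delta+o(1).$$
Here $\psi$ and $\delta$ are arbitrary.
\end{proof}

By the spectral theorem, $U_{t/N}^N\to P_t$ as operators from $L^2$ to $W^{1,2}$, uniformly in $i$. Thus $\nabla P_t\phi$ is defined on $\Omega$ for every $\phi\in L^\infty(\Omega)$, no energy is lost in the limit, and
\begin{equation}\label{gradient}
|\nabla P_{t+s}\phi|\le P_s|\nabla P_t\phi| .
\end{equation}
For smooth $\Psi$, the following identity also passes to the limit:
\begin{equation}\label{chain}
P_s\Psi(P_t\phi)-\Psi(P_{t+s}\phi)=\int_0^sP_\sigma\big(\Psi''(P_v\phi)|\nabla P_v\phi|^2\big)\,d\sigma,\qquad v=t+s-\sigma .
\end{equation}
Write $\Var_t\phi=P_t\phi^2-(P_t\phi)^2$. As in \cite{BGL}, taking $\Psi$ quadratic or exponential gives
\begin{equation}\label{variance}
2t|\nabla P_t\phi|^2\le\Var_t\phi,\qquad \Var_t\psi\le2tL^2,\qquad P_te^{a\psi}\le e^{aP_t\psi+a^2L^2t}.
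\end{equation}
Here $\psi$ is any bounded function whose representatives have uniformly square integrable gradients, with $|\nabla\psi|\le L$ in the limit.

A set or function is {\it invariant} if it is fixed by $V$ and by all $P_t$. Let $\cI$ be the $\sigma$-algebra of invariant sets. A bounded invariant function has representatives whose gradients tend to zero in $L^2$, obtained by applying $P_1$. We use these as cutoff functions.

\subsection{Fisher information}
\begin{define}
A {\it system} is an invariant set $\Omega'$ of positive measure, with a von Neumann algebra $\mathcal A\subset L^\infty(\Omega')$ which contains the smooth functions on $X$ and is preserved by $V$ and the $P_t$. It has {\it dimension at most $m'$} if, at almost every point, the vectors $\nabla P_t\phi$ for $\phi\in\mathcal A$ lie in a subspace of dimension $m'$.
\end{define}

Let $\pi_t^z(A)=P_t1_A(z)$ for sets $A$ in $\mathcal A$. For a subgroup $W\subset V$, let $\bar\pi_t^z$ be the $W$-average of $\pi_t^z$. We define
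$$\sS_t^W(z)=\max_{\gamma\in W}\|\pi_t^z-\pi_t^{\gamma z}\|,\qquad \sH_t^W(z)=\int\log\frac{d\pi_t^z}{d\bar\pi_t^z}\,d\pi_t^z,$$
$$\sI_t^W=\sup\sum_A\frac{|\nabla P_t1_A|^2}{P_t1_A},\qquad \sD_t^W=2t\,\sI_t^W .$$
The total variation distance takes values in $[0,1]$. The functions $\sS$ and $\sH$ are understood as essential suprema over finite partitions in $\mathcal A$ whose parts are permuted by $V$. For $\sI$ we use partitions into $W$-invariant sets. Countably many partitions suffice in any argument below, so we may treat the $\pi^z_t$ as Markov kernels on a countably generated $\sigma$-algebra. All inequalities hold almost everywhere, and ``there is a point'' means that there is a set of such points of positive measure. We regard $P_s\phi(z)$ as the expectation of $\phi$ at a random point reached from $z$ after time $s$.

\begin{lemma}\label{facts}
In a system of dimension at most $m'$ the following hold.
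\begin{enumerate}
\item $\sD^W_t\le\sD_t^{W'}\le m'$ for $W'\subset W$. The functions $\sS^W_t$, $\sH^W_t$ and $\sD^W_t$ are nonincreasing in $t$. Also $\sI^W_{t+s}\le P_s\sI^W_t$ and $\sS^W_{t+s}\le P_s\sS^W_t$.
\item With $v=t+s-\sigma$, and with $1$ denoting the trivial subgroup,
$$P_s\sH^W_t-\sH^W_{t+s}=\int_0^sP_\sigma(\sD_v^1-\sD_v^W)\,\frac{d\sigma}{2v}.$$
\item If $\|\pi_t^z-\pi_t^{\gamma z}\|\le1-\delta$, then $\|\pi_{t+T}^z-\pi_{t+T}^{\gamma z}\|^2\le2(t/T)\log(5/\delta)$.
\item $\sH_t^W\le2(1+m\log p)\sS_t^W$. If $W\ne1$, then $\sS^W_t\to1$ uniformly as $t\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Cauchy-Schwarz inequality, $\sI_t^W$ is the sum over an orthonormal frame of $\sup_\phi(\nabla_eP_t\phi)^2/\Var_t\phi$, where $\phi\in\mathcal A$ is $W$-invariant. So Equation \ref{variance} gives $\sD\le m'$. For quadratic $\Psi$, the integrand in Equation \ref{chain} is nondecreasing in $\sigma$. Hence $\Var_u(P_{t-u}\phi)\le(u/t)\Var_t\phi$ for $u<t$, and $\sD_u\ge\sD_t$. The inequality for $\sI_{t+s}$ follows from Equation \ref{gradient} and the Cauchy-Schwarz inequality. The remaining statements in (1) follow from convexity.

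For (2), apply Equation \ref{chain} with $\Psi(x)=x\log x$ to the functions $1_A$ of a partition and to their $W$-averages. Subtract, sum over $A$, and refine the partition.

For (3), let $|\phi|\le1$ and $\psi=P_T\phi$, so that $|\nabla\psi|^2\le1/(2T)$. Put $r^2=2(t/T)\log(5/\delta)$. By Equation \ref{variance}, under each of $\pi_t^z$ and $\pi_t^{\gamma z}$ the function $\psi$ is within $r$ of its mean outside a set of measure less than $\delta/2$. The two measures have a common part of mass $\delta$. So the two means differ by at most $2r$.

The first part of (4) holds because $d\pi/d\bar\pi\le|W|$. For the second, embed $X$ in a Euclidean space. The embedding has bounded gradient, so its variance under $\pi_t^z$ is $O(t)$. The images of $x$ and $\gamma x$ are a definite distance apart for all $x$ and all $\gamma\neq1$.
\end{proof}

We will use two consequences repeatedly:
\begin{align}
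P_s\sH_u^W&\le\sH_t^W+m\log(2s/u)&&\text{for } t,u\le s,\label{moveH}\\
P_s\sD^W_v&\ge(1-s/T)\sD_T^W&&\text{for } v\le T-s.\label{moveD}
\end{align}

\subsection{Counting directions}
Informally, $\sD_T^W$ counts the directions in $\Omega/W$ which are visible at time $T$. We show that each generator of $W$ which is invisible at that time accounts for one further direction.

In this subsection $p\to\infty$ along a sequence, with one system for each $p$. We pass to subsequences freely. Put $\ell=\lceil\log\log p\rceil$, and call a quantity {\it moderate} if it is $O(\ell^N)$ for some $N$. A pair $(j,d)$ is {\it attained} if, for each large $p$, there are a subgroup $W$ of rank $j$, a time $T$ and a point at which $\sD_T^W\ge d$ and $\sH^W_{T/\ell}$ is moderate.

\begin{prop}\label{count}
If $(j,d)$ is attained in systems of dimension at most $m'$, then $j+d\le m'$.
\end{prop}
\begin{proof}
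By Lemma \ref{facts}, it is enough to show that $(j-1,d+1-6\epsilon)$ is attained whenever $j\ge1$ and $\epsilon>0$. We omit the superscript $W$.

{\it Step 1.} We find a point $z$ and times $\tau\ge T/2$ and $t\le T/\ell$ such that
\begin{equation}\label{transition}
\sD_\tau(z)\ge d-3\epsilon,\qquad \sS_t(z)>1/2,
\end{equation}
and such that $\sH_v(z)\le\kappa(1+\log(t/v))^3$ for all $v\le t$, with $\kappa$ moderate.

Let $T'=(1-4/\ell)T$ and $Q_\tau=2T'\sI_\tau$ for $\tau\ge T'$. Then $0\le Q_\tau\le\sD_\tau\le m$ and $Q_\tau\le P_sQ_{\tau-s}$. Put $L_a=(2T/\ell)(2\ell)^{-a}$ and $\beta_a=m^2\ell^{-a/2}$. We construct points $z_a$ and times $\tau_a$ with $\sH_{L_a/2}(z_a)$ moderate, uniformly in $a$, and
$$P_{L_a}(Q_{\tau_a-L_a}^2)(z_a)-Q_{\tau_a}^2(z_a)\le\beta_a .$$
For $a=0$, use the given point and $\tau_0=T$.

The function $s\mapsto P_s(Q^2_{\tau_a-s})(z_a)$ is nondecreasing. So it increases by at most $\beta_a/\ell$ on some interval $[s,s+L_{a+1}]\subset[L_a/2,L_a]$. Put $\tau_{a+1}=\tau_a-s$, and consider the random point reached from $z_a$ after time $s$. By Markov's inequality and Equation \ref{moveH}, with probability $1-O(\ell^{-1/2})$ it satisfies the displayed inequality for $a+1$ and also
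$$\sH_{2^{-h}L_a}\le\ell h^2\big(\sH_{L_a/2}(z_a)+m(h+1)\big)\quad\text{for all integers } h\ge1 .$$
For $a=0$, the probability that $Q$ drops by less than $\epsilon$ is at least $\epsilon/(m+\epsilon)$. For $a\ge1$, the mean square increment of $Q$ is at most $\beta_a$, so $Q$ drops by at most $2\sqrt{\beta_a}$ with probability at least $3/4$. Choose $z_{a+1}$ with all these properties.

Let $t=L_{a+1}/\log^3p$. If $\sS_t(z_{a+1})>1/2$, we stop. Otherwise Lemma \ref{facts}(3) gives $\sS_{L_{a+1}/2}(z_{a+1})\le1/\log p$. Then $\sH_{L_{a+1}/2}(z_{a+1})\le C$, and we continue. The process stops by Lemma \ref{facts}(4). All $\tau_a$ are at least $T'$, and the total drop of $Q$ is at most $2\epsilon$. This completes Step 1.

{\it Step 2.} We find a nontrivial character $\chi$ of $W$ and a $\chi$-equivariant function $\phi$ with $|\phi|\le1$ and $|P_t\phi(z)|\ge c_1$, where $\log(1/c_1)$ is moderate.

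Let $u=t/\ell^N$ and $\kappa_1=1+\sH_u(z)$. For $N$ large, $\kappa_1u/t\to0$. Put $B=e^{4\kappa_1}$, and let $r$ be the density $d\pi_u^z/d\bar\pi_u^z$, replaced by zero where it exceeds $B$. Then $\int r\,d\bar\pi_u^z\ge1/2$. The average over $\gamma\in W$ of $\int r\cdot(r\circ\gamma)\,d\bar\pi^z_u$ is therefore at least $1/4$. Hence the set $S$ of those $\gamma$ with $\|\pi_u^z-\pi_u^{\gamma z}\|\le1-1/(8B)$ has density at least $1/(8B)$. By Lemma \ref{facts}(3), $\|\pi_t^z-\pi_t^{\gamma z}\|=o(1)$ uniformly on $S$.

Let $\nu$ be the law of the difference of two independent uniform elements of $S$. Its Fourier coefficients are nonnegative, with sum $|W|/|S|\le8B$. For $\pi=\pi_t^z$ we have $\|\nu*\pi-\pi\|=o(1)$, while $\|\pi-\bar\pi\|\ge1/4$ by Equation \ref{transition}. Expand $\nu*\pi-\bar\pi$ in characters. Some nontrivial isotypic component of $\pi$ must have norm at least $c/B$, and this gives $\phi$.

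{\it Step 3.} Let $W'=\ker\chi$, $s=tc_1^2/\ell^2$ and $u=s\exp(-\ell^{N'})$, where $N'$ is so large that $\sH_s(z)=o(\ell^{N'})$. The function $\psi=P_{t-s-u}\phi$ has $|\nabla\psi|^2\le C/t$. By Equation \ref{variance}, the random point $y$ reached from $z$ after time $s$ has $|P_u\psi(y)|\ge c_1/2$ with probability $1-o(1)$.

For such $y$, consider the $W'$-invariant set on which $\psi$ is within $c_1\sqrt{u/s}$ of $P_u\psi(y)$. Its measure for $\pi^y_u$ is $1-o(1)$. Since $W$ multiplies $\psi$ by all $p$-th roots of unity, its measure for $\bar\pi^y_u$ is at most $C\sqrt{u/s}+1/p\le C\sqrt{u/s}$. Now $\sH^W-\sH^{W'}$ is the relative entropy of $\pi$ and $\bar\pi$ on the $W'$-invariant sets. Hence
$$P_s(\sH_u^W-\sH_u^{W'})(z)\ge(1-o(1))\tfrac12\log(s/u).$$
By Lemma \ref{facts}(2), the average of $P_\sigma(\sD_v^{W'}-\sD_v^W)(z)$ with respect to $d\sigma/v$ is at least $1-o(1)$, where $v=s+u-\sigma$. The range $\sigma<s/2$ has negligible weight. By Equations \ref{moveD} and \ref{transition}, there is $\sigma\in[s/2,s]$ with $P_\sigma\sD_v^{W'}(z)\ge d+1-5\epsilon$. Equation \ref{moveH} shows that $P_\sigma\sH^W_{v/\ell}(z)$ is moderate, and $\sH^{W'}\le\sH^W$. So there is a point at which $\sD_v^{W'}\ge d+1-6\epsilon$ and $\sH^{W'}_{v/\ell}$ is moderate.
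\end{proof}

\subsection{The case of equality}
Proposition \ref{count} allows $j=m$, and flat tori show that it must. To exclude this case we produce a parallel vector field. We first need a Poincar\'e inequality in the spirit of E. Milman's theorem \cite{Mil}.

\begin{lemma}\label{poincare}
There are absolute constants $c_0$ and $C$ with the following property. Use the algebra $L^\infty(\Omega)$, and suppose that $\mathbb E[\sD_s^V|\cI]<c_0$ on an invariant set $\Omega'$ with cutoff functions $\eta_i$. Then every bounded sequence $f$ of $V$-invariant functions satisfies
$$\int_{\Omega'}(f-\mathbb E[f|\cI])^2\,d\mu\le Cs\lim\int\eta_i^2|\nabla f_i|^2\,d\mu_i .$$
\end{lemma}
\begin{proof}
Subtract a conditional median, take positive and negative parts, and multiply by $\eta_i$. We may then assume that $f\ge0$ and that $A=\{f>0\}\subset\Omega'$ has conditional measure at most $1/2$. Let $\tau=Ns$ and suppose that $\lim\int(20\tau|\nabla f|^2-f^2)<0$. We obtain a contradiction for a large absolute constant $N$.

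Let $h_i$ minimize this integral among $V$-invariant functions with $0\le h_i\le f_i$. The limit $h$ is nonzero and vanishes off $A$. Downward variations give $20\tau\Delta h\ge-h$. Hence $w=U_\tau h^2$ satisfies
$$h^2\le\tfrac{11}{10}w,\qquad 2\tau U_\tau|\nabla h|^2\le\tfrac{11}{10}w .$$
Lemma \ref{approx}(3) gives $|\nabla w|\le2U_\tau(h|\nabla h|)\le C\tau^{-1/2}w$ in the limit.

The set $\Omega''=\{w>0\}\subset\Omega'$ is invariant. Let $\psi=\log(1+w/\delta)$. Then $|\nabla\psi|^2$ and $|\Delta\psi|$ are uniformly integrable, and in the limit they are bounded by $C\tau^{-1}1_{\Omega''}$. For small $\delta$,
$$\int|\nabla\psi|^2=\frac1\tau\int\frac{w-h^2}{w+\delta}\ge\frac{\mu(\Omega'')}{3\tau}.$$
Since $\|P_s\psi-\psi\|_2\le\sqrt s\,\|\nabla\psi\|_2$, for $N$ large we get $\int\langle\nabla\psi,\nabla P_s\psi\rangle\ge\mu(\Omega'')/(4\tau)$. But $|\nabla P_s\psi|^2\le\sI_s^V\Var_s\psi\le C\sD_s^V/\tau$. This is impossible if $c_0$ is small.
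\end{proof}

\begin{proof}[Proof of Theorem \ref{ricci}]
We begin with the algebra $L^\infty(\Omega)$. By Lemma \ref{facts}, the limit $\sS_\infty$ of $\sS_T^V$ as $T\to\infty$ is invariant and takes only the values $0$ and $1$. Given a finite partition whose parts $A$ are permuted by $V$, put $\Xi=((P_T1_A+\delta)^{1/2})_A$, and let $\Xi'$ be $\Xi$ minus its $V$-average. Then
\begin{equation}\label{reiter}
|d\Xi'|^2\le m/(8T).
\end{equation}
For a fine partition and small $\delta$, we have $|\Xi'|\ge1/8$ on $\{\sS_T^V>1/2\}$, apart from a set of arbitrarily small measure.

Suppose that $\sS_\infty=1$ almost everywhere. Choose equivariant representatives of $\Xi'$ with values in some $\mathcal R^N$. Let $\vartheta$ be a cutoff equal to $1$ on $[0,1/20]$ and to $0$ beyond $1/10$. Normalizing $(\Xi',\vartheta(|\Xi'|)F_0)$ gives markings whose energy is arbitrarily small when $T$ is large. So it remains to exclude, for large $p$, that $\{\sS_\infty=0\}$ has positive measure.

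{\it Choice of scale.} Let $\theta=c_0/(4m)$. There are $T$ and an invariant set $\Omega'$ of positive measure on which
$$\mu(\sS_{2T}^V>1/2\,|\,\cI)\le\theta<\mu(\sS_T^V>1/2\,|\,\cI).$$
Put $t=T/\ell$ and $s=T/\ell^2$. Lemma \ref{facts} bounds $\sH^V_{T\log^3p}$ by a constant on $\{\sS^V_{2T}\le1/2\}$. The $P_\sigma$ preserve $\mu(\,\cdot\,|\cI)$, so Equation \ref{moveH} gives $\mu(\sH^V_{s/\ell}>\ell^3\,|\,\cI)\le2\theta$ on $\Omega'$. By Proposition \ref{count}, $\sD_s^V\le c_0/4$ wherever $\sH^V_{s/\ell}\le\ell^3$, once $p$ is large in terms of $m$. Thus Lemma \ref{poincare} applies to $\Omega'$ and to its invariant subsets.

Now use Equation \ref{reiter}, and shrink $\Omega'$. A component of $\Xi'$, multiplied by an invariant function, gives a function $f$ which is equivariant for a nontrivial character $\chi$ and has $\mathbb E[|f|^2|\cI]=1$ and $\mathbb E[|\nabla f|^2|\cI]\le C/T$ on $\Omega'$. Apply Lemma \ref{poincare} to $|f|$. It shows that for $\phi=f/\max(1,|f|)$ the expression
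\begin{equation}\label{GL}
t|\nabla\phi|^2+\tfrac12(1-|\phi|^2)^2
\end{equation}
has conditional mean $O(1/\ell)$ on $\Omega'$.

{\it A parallel field.} Let $\phi_i$ minimize the integral of Expression \ref{GL} among $\chi$-equivariant complex functions on $X$. Put $\rho=|\phi|^2$. Then $\rho\le1$ and $-t\Delta\phi=(1-\rho)\phi$. So $\phi=U_t((2-\rho)\phi)$, and $|\nabla\phi|^2\le C/t$ in the limit. Comparison with the previous function, pasted in by cutoffs, shows that $\bar\rho=\mathbb E[\rho|\cI]\ge3/4$ on $\Omega'$.

Let $j=\operatorname{Im}(\bar\phi\,d\phi)$. We have
$$\dv j=0,\qquad\rho\,dj=d\rho\wedge j,\qquad\rho|\nabla\phi|^2=|j|^2+\tfrac14|\nabla\rho|^2 .$$
Take $Y$ for $\phi$ as in Lemma \ref{approx} and put $J=\eta_i\operatorname{Im}(\bar\phi Y)$. If $K_i$ grows slowly enough, then $\dv J\to0$ in $L^2$, and $J$ and $dJ$ represent $j$ and $dj$ on $\Omega'$ with no loss of $L^2$ norm. Write $E=\int_{\Omega'}|\nabla\rho|^2$. Distinguishing $\rho\ge1/2$ from $\rho<1/2$ gives
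$$|dj|^2\le Ct^{-1}|\nabla\rho|^2+Ct^{-2}(\rho-\bar\rho)^2\quad\text{on }\Omega'.$$
By Equation \ref{bochner}, the curvature hypothesis and Lemma \ref{poincare},
\begin{equation}\label{parallel}
\lim\int\big(|\nabla J|^2+b\,g_0(J,J)\big)\le CE/t .
\end{equation}
On the other hand, $\Delta\rho=2|\nabla\phi|^2-2\rho(1-\rho)/t$. On $\Omega'$ this differs from an invariant function by at most
$$Ct^{-1/2}\big(\,\big||j|-\mathbb E[|j|\,|\cI]\big|+|\nabla\rho|\,\big)+Ct^{-1}|\rho-\bar\rho| .$$
Multiply by $\rho-\bar\rho$ and integrate. Apply Lemma \ref{poincare} to $\rho$ and to a truncation of $|J|$, and use Equation \ref{parallel}. The result is $E\le C(s/t)^{1/2}E$, so $E=0$ for large $p$.

Thus $\nabla J$ and $|J|_{g_0}$ tend to zero in $L^2$. We may now truncate $J$ so that it is uniformly bounded. The function $|j|$ is invariant on $\Omega'$. Where it vanishes, $\nabla\phi=0$, so $P_\sigma\phi=\phi\ne0$ for all $\sigma$. This contradicts $\sS_\infty=0$. Hence $j\ne0$ on $\Omega'$.

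{\it Removing a direction.} Consider bounded sequences $f$ with $\|\nabla f\|_2$ bounded and $J(f)\to0$ in $L^1$. They form an algebra which is preserved by $V$. It contains the smooth functions on $X$, since $|J|_{g_0}\to0$. We claim that it is preserved by $U_\tau$. Let $u=U_\tau f$ and $v=U_\tau\psi$, where $\psi$ is any bounded sequence. Then
$$\int J(u)\psi-\int J(f)v=-\tau\int\big(J(u)\Delta v+J(v)\Delta u\big)+o(1).$$
Take fields $Y_u$ and $Y_v$ from Lemma \ref{approx}, with $K_i$ growing slowly. Their derivatives are asymptotically symmetric and $\nabla J\to0$. So the last integral is $-\int J\langle Y_u,Y_v\rangle+o(1)$, which tends to zero because $\dv J\to0$. This proves the claim.

These sequences therefore generate a system on $\Omega'$ in which all gradients are orthogonal to $j$. It has dimension at most $m-1$. Passing to a subalgebra does not increase $\sH$, so there are still points with $\sH^V_{s/\ell}\le\ell^3$. For large $p$ this contradicts Proposition \ref{count} for the pair $(m,0)$.
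\end{proof}

\section{A Margulis lemma for scalar curvature}
Let $\tilde X\to X$ be a regular cover with finite group $G$. The {\it rank} of a connected open subset of $X$ is the rank of the stabilizer of a component of its preimage. Ranks are defined as in the introduction, with $p_0$ at least the constant of Theorem \ref{ricci}.

\begin{theorem}\label{margulis}
Let $g_0$ be any metric on $X$ and let $\eta>0$. There are a smooth map $\Phi:X\to\R^N$ and $\delta>0$ with the following properties.
\begin{enumerate}
\item A connected open set whose image under $\Phi$ has diameter at most $\delta$ has rank at most $m-1$.
\item For every $K>0$ there is an enlargement of $g_0$ with loss $\eta$ for which $\Phi$ is within $\delta/10$ of a smooth $K$-Lipschitz map.
\end{enumerate}
In particular, for every $L$ there is such an enlargement in which all balls of radius $L$ have rank at most $m-1$.
\end{theorem}

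We may assume that $X$ is connected. Consider the finitely many surjections $q:H\to(\Z/p\Z)^m$ with $H\subset G$ and $p\ge p_0$. A {\it marking} will now mean a family $F=(F_q)$ of markings of the manifolds $\tilde X/\ker q$. The values $F_q(\gamma x)$, for $\gamma\in G$, define an equivariant map $F:\tilde X\to\mathcal E^N$, where $\mathcal E$ is a fixed orthogonal representation of $G$. Its energy density $|dF|^2$ is a function on $X$. We again fix one marking $F_0$.

\subsection{A variational argument}
\begin{prop}\label{energy}
For all $A,\eta>0$ there are an enlargement $g$ of $g_0$ with loss $\eta$, a measure $\mu$ and a marking $F$ such that $R_\mu(g)\ge\lambda(g_0)-\eta+A|dF|_g^2$.
\end{prop}
\begin{proof}
Suppose not. Put $b=\eta/(8m)$ and $\kappa=\eta/(16A)$. A {\it state} $(g,w,a,L,\rho)$ consists of an enlargement $g\le Lg_0$ with loss $\eta$, a number $a\in[0,2A]$, a smooth function $w$ with $w\ge a|dF|_g^2$ for some marking $F$, and a scale $\rho\le1$. We require each point to be the centre of a chart $\psi$, defined on the unit ball, with the following properties:
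\begin{enumerate}
\item $\rho^{-2}\psi^*g$ is the Euclidean metric at the origin;
\item the first derivatives of $\rho^{-2}\psi^*g$ and $\rho^{-2}\psi^*g_0$ have $C^{1,1/2}$ norm at most a small constant $c_m$;
\item $\rho^2w\circ\psi$ has $C^1$ norm at most $1$.
\end{enumerate}
Norms {\it at scale $\rho$} are those in which derivatives are weighted by the corresponding powers of $\rho$.

Let $\Lambda$ be the lowest eigenvalue of $-4\Delta_g+R_g-b\tr_gg_0-w$. Let $\mu=e^{-f}d\mathrm{vol}_g$ be the probability measure for which $e^{-f/2}$ is the ground state. The values of $\Lambda$ are bounded above, since otherwise the proposition would hold with $F=F_0$. For small $\epsilon$, choose a state which nearly maximizes
$$\Lambda+\kappa a-\epsilon\log(L/\rho).$$
Comparison with $g=g_0$, $w=0$, $a=0$ gives $\Lambda>\lambda(g_0)-\eta/2$, and bounds $L/\rho$ in terms of $\epsilon$. Since the proposition fails, $a<A$. The Harnack and Schauder estimates bound the derivatives of $f$ in $C^{1,1/2}$ at scale $\rho$. From now on, constants may depend on $g_0$, $G$, $A$ and $\eta$, but not on $\epsilon$.

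Let $h\ge0$ be a tensor with bounded $C^{2,1/2}$ norm at scale $\rho$, and let $w'$ have bounded $C^1$ norm at that scale. Shrinking the charts shows that $(g+th,w+tw')$ satisfies (1)--(3) with $(1-Ct)\rho$. The spectral gap is bounded below in terms of $\epsilon$, by the Harnack inequality and the Poincar\'e inequality of $g_0$. So $\Lambda$ agrees with its linearization up to $C(\epsilon)t^2$. Choosing the state close enough to the supremum, we conclude that the derivative of $\Lambda+\kappa a$ along every such variation through states is at most $C\epsilon$.

Scaling $(w,a)$ by $1-t$ shows that $\int w\,d\mu\le C$. For $\mathcal T=\Ric_\mu-bg_0$ we thus have
\begin{equation}\label{euler}
\int\tr\mathcal T\,d\mu=\Lambda+\int w\,d\mu\le C,\qquad\int\langle\mathcal T,h\rangle\,d\mu\ge-C\epsilon\|h\|_{C^{2,1/2}}\quad(h\ge0).
\end{equation}

{\it Every marking has definite energy.} Let $F'$ be a marking, and let $e(x)$ be the average of $|dF'|^2$ over the ball of radius $\rho/2$ about $x$. The cover is trivial over the charts. Combining local averages of $F'$ by a partition of unity at scale $\rho$ gives equivariant maps $\phi_q$ with $|\phi_q|\le1$. By the local Poincar\'e inequality,
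$$|d\phi_q|^2+\rho^{-2}(1-|\phi_q|^2)\le C\min(\rho^{-2},e).$$
Normalizing $(\phi_q,(1-|\phi_q|^2)F_{0,q})$ gives a marking $F''$. Its energy density has a smooth majorant $w'$ such that $\rho^2w'$ is bounded in $C^1$ at scale $\rho$ and $\int w'\,d\mu\le C\int|dF'|^2d\mu$. This is the normalization in (3). The variation $(w+tw',a+t)$ passes through states, with the marking $(\sqrt a\,F,\sqrt t\,F'')/\sqrt{a+t}$. Hence $\int w'\,d\mu\ge\kappa-C\epsilon$, and so
\begin{equation}\label{definite}
\int|dF'|_g^2\,d\mu\ge c\quad\text{for every marking } F'.
\end{equation}

{\it Smoothing the curvature.} Run the Ricci-DeTurck flow from $\rho^{-2}g$, with a mollification of this metric as background, and multiply the result by $\rho^2$. Call it $g_s$. By standard parabolic theory, it exists for a time depending only on $m$, with uniform $C^{2,1/2}$ bounds at scale $\rho$. Let $f_s$ solve the heat equation in the same gauge, with $f_0=f$. Then $g_s$ and $\mu_s=e^{-f_s}d\mathrm{vol}_{g_s}$ agree with $g$ and $\mu$ up to factors $1+O(s)$.

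Along the Ricci flow, both the Ricci tensor and the Hessian of a solution of the heat equation solve the Lichnerowicz heat equation (see \cite{CLN}). So $\mathcal T_s=\Ric_{\mu_s}-bg_0$ solves that equation, in DeTurck gauge, up to a bounded source term. Prescribe a smooth tensor $0\le h_s\le g_s$ at a small time $s$, and solve backwards the adjoint equation with respect to $e^{-f}d\mathrm{vol}_{g_s}$. This is a heat equation with scalar drift and a bounded zeroth order term, and its coefficients are bounded in H\"older norm. The maximum principle and the Schauder estimates give $h_0\ge-Csg$ and $\|h_0\|_{C^{2,1/2}}\le C(s)$. Applying Equation \ref{euler} to $h_0+Csg$, we get
$$\int\langle\mathcal T_s,h_s\rangle e^{-f}d\mathrm{vol}_{g_s}=\int\langle\mathcal T,h_0\rangle\,d\mu+O(s)\ge-Cs-C(s)\epsilon .$$
Thus $\int|\mathcal T_s^-|\,d\mu_s\le Cs+C(s)\epsilon$. Let $s\to0$ and let $\epsilon\to0$ much faster. Theorem \ref{ricci}, applied to each $\tilde X/\ker q$, now contradicts Equation \ref{definite}.
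\end{proof}

\subsection{From energy to distance}
\begin{proof}[Proof of Theorem \ref{margulis}]
Define $\iota(y)=(\sum_{\gamma\in G}(\gamma y)^{\otimes j})_{1\le j\le|G|}$ for $y\in\mathcal E^N$. These power sums separate $G$-orbits. On the ball which contains the values of markings, $\iota$ is Lipschitz. There is also $\delta>0$ such that $|\iota(y)-\iota(y')|\le\delta$ implies $\operatorname{dist}(y',Gy)\le1/(4|G|)$ on this ball. Both constants are independent of $N$, because $O(N)$ moves any two points into a subspace of fixed dimension.

For any marking $F$, the map $\Phi=\iota\circ F$ descends to $X$ and satisfies (1). Indeed, $F$ maps a component of the preimage of the open set into a set of diameter at most $1/2$. The unit vectors $F_q(hx)$, for $h\in H$, sum to zero. So the stabilizer of the component cannot contain the domain $H$ of any $q$.

To obtain (2) we need a Lipschitz bound which does not depend on $A$. Fix a finite cover of $X$ by balls $B_j$ and a subordinate partition of unity $\chi_j$. Fix cutoffs $\omega_j$, compactly supported in $B_j$ and equal to $1$ on the support of $\chi_j$. Take $g$, $\mu$ and $F$ from Proposition \ref{energy}. Over $B_j$ we regard $F$ as a map to $\mathcal E^N$. Apply Lemma \ref{local} to these maps in succession, with constants $\alpha$ and $K_1\le1$, and call the results $F_j$. If $A$ is a large multiple of $\alpha$, the new metric $g'$ satisfies
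$$R_\mu(g')\ge\lambda(g_0)-2\eta+\tfrac14\alpha^2K_1^2\,\Theta,\qquad\Theta=\sum_j1_{\{\omega_j=1\}}|F_j-F|^2 .$$
Compose each $F_j$ with a smooth bounded contraction which is the identity on the ball above. The equivariant map $\phi=\sum\chi_jF_j$ then satisfies
$$|\phi-F|^2+|d\phi|_{g'}^2\le C\min(1,K_1^2+\Theta).$$
Normalizing $(\phi_q,(1-|\phi_q|^2)F_{0,q})$ gives a marking $F'$ with the same bound on $|dF'|^2$. The same is true of $\Phi=\iota\circ F'$. The constant $C$ is independent of $A$, $\alpha$ and $K_1$.

Let $\alpha_1$ be the constant in Corollary \ref{stretch} for the Lipschitz bound $\sqrt C$, the distance $\delta/10$ and $\eta$. Choose $K_1$ small, then $\alpha$ large, and then $A$ large. We obtain $R_\mu(g')\ge\lambda(g_0)-3\eta+\alpha_1|d\Phi|^2$. Corollary \ref{stretch} now gives (2) with loss $4\eta$, and $\eta$ was arbitrary.
\end{proof}

\section{Covers and $\zkz$-cup products}
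We now fix $p_0>7$ so that Theorem \ref{ricci} holds for all $m\le7$. The open $L$-neighbourhood of a set $A$ is denoted by $N_L(A)$.

\subsection{Necks}
\begin{lemma}\label{neck}
Let $2\le m\le7$ and let $\phi:X\to\R$ be smooth and $K$-Lipschitz. There is a smooth domain $E$ with $\{\phi\ge1\}\subset E\subset\{\phi>-1\}$ and boundary $\Sigma\subset\{|\phi|<1\}$, possibly empty, with the following property. For every $r$ there is an enlargement of $g$ with loss $4\pi^2K^2$ which contains a region arbitrarily $C^\infty$-close to the product $(\Sigma,g|_\Sigma)\times[-r,r]$. Its slices are arbitrarily $C^\infty$-close to $\Sigma$ in $(X,g)$. Moreover, $\lambda(g|_\Sigma)\ge\lambda(g)-4\pi^2K^2$.
\end{lemma}
\begin{proof}
Choose $\mu$ with $R_\mu(g)\ge\lambda(g)$. Let $\theta(s)=2\pi K\tan(\pi s)$ until $|\theta|$ exceeds a large constant $C_1$, and continue it with bounded positive slope so that $\theta^2-2K\theta'\ge-4\pi^2K^2$. Solve $\dv Z=\theta(\epsilon u-\phi)$. By Lemma \ref{graph}, the metric $g+du^2$ is obtained at cost $4\pi^2K^2$.

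The functions $\epsilon u$ are bounded by the maximum principle. Testing the equation against $\epsilon u$ bounds them in $W^{1,1}$. So they converge in $L^1$ to some $v$ along a sequence $\epsilon\to0$. Choose $c\in(-1/4,1/4)$ such that $\{v=c\}$ is null, and put $E=\{v>c\}$. The subgraphs of $u-c/\epsilon$ converge locally in $L^1$ to $E\times\R$. Their normal fields calibrate them, so they locally minimize weighted perimeter plus $\int\theta(c+\epsilon t-\phi)$. Hence $E$ minimizes weighted perimeter plus $\int_E\theta(c-\phi)\,d\mu$.

Since $m\le7$, the boundary of $E$ is smooth. The regularity theorem for almost minimizers then shows that the graphs converge smoothly to $\Sigma\times\R$ on compact sets (see \cite{Mag}). Fix regular levels of $\phi$ near $\pm7/8$, and extend their unit normals to vector fields of length at most one. If $C_1$ exceeds the divergences of these fields, comparison puts $\Sigma$ between the two levels and gives the inclusions. The bound on $\lambda(g|_\Sigma)$ follows by using test functions supported in long necks.
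\end{proof}

\subsection{The inequality between dimension and rank}
\begin{prop}\label{cover}
For $1\le m\le7$ and $\eta>0$ there is $K=K(m,\eta)>0$ with the following property. Let $(X,g)$ be given with a finite regular cover and with $\lambda(g)>\eta$. Let $\Psi:X\to\R^N$ be smooth and $K$-Lipschitz, and let $L>0$. Then there are an enlargement with loss $\eta$ and closed sets $A_1,\dots,A_{m-1}$ covering $X$ such that, in the new metric, each component of $N_L(A_i)$ has rank at most $i$ and has image of diameter at most $1$ under $\Psi$.
\end{prop}
\begin{proof}
For $m=1$ the manifold is empty, since circles have $\lambda=0$. Let $m\ge2$. We call a connected open set {\it $i$-good} if it has the two properties required of the components of $N_L(A_i)$.

Take $\Phi$ and $\delta$ from Theorem \ref{margulis}, with loss $\eta/4$. Choose $K$ so that Corollary \ref{stretch}, with distance $1/10$, applies to $\Psi$ at cost $\eta/4$. With total loss $\eta/2$ we can then approximate $\Phi$ and $\Psi$, within $\delta/10$ and $1/10$, by maps with arbitrarily small Lipschitz constant. Compose these maps with a fixed finite family of bump functions on their targets. This gives functions $\phi_1,\dots,\phi_J:X\to[-2,2]$ such that the sets $\{\phi_j\ge1\}$ cover $X$ and every component of $\{\phi_j>-2\}$ is $(m-1)$-good. The number $J$ does not depend on their Lipschitz constant.

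Put $\eta'=\eta/(8J)$ and $L_j=4^{J-j}L_J$, where $L_J\ge4L$ is large compared with $1/K(m-1,\eta')$. Take the Lipschitz constant so small that the loss in Lemma \ref{neck} is at most $\eta'$, and that $N_{L_0}(\{\phi_j\ge-1\})\subset\{\phi_j>-2\}$ for all $j$. These properties persist under enlargement.

We now treat $j=1,\dots,J$ in turn. After step $j$ we will have hypersurfaces $\Sigma_1,\dots,\Sigma_j$, which bound domains as in Lemma \ref{neck}. Their union will be covered by closed sets $A_1,\dots,A_{m-2}$ such that every component of $N_{L_j}(A_i)$ is $i$-good. Initially the $A_i$ are empty.

At step $j$, let $d_i$ be the distance to $A_i$ in the current metric, truncated at $5L_j$. Apply Lemma \ref{neck} to $\phi_j$. The resulting hypersurface $\Sigma$ has $\lambda>\eta'$. Apply the induction hypothesis to $\Sigma$ with loss $\eta'$, length $2L_j$ and a smooth approximation of the map $(d_i/L_j)_i$. We obtain a path of metrics $\gamma_s\ge\gamma_0$ on $\Sigma$, which we may take to be smooth in $s$, and sets $A_i'$.

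Choose a very long neck. On it, add $\gamma_{s(t)}-\gamma_0$ to the metric, where $s(t)$ varies slowly, equals $1$ for $|t|\le r/4$ and vanishes for $|t|\ge r/2$. Weight each slice by the square of its ground state. The weighted scalar curvature of $dt^2+\gamma_{s(t)}$ is then at least $\min_s\lambda(\gamma_s)-O(r^{-2})$. A partition of unity with gradient $O(1/r)$ combines this with the estimate on the rest of $X$. The same argument applies to $\tau s(t)$ for $0\le\tau\le1$. So step $j$ is an enlargement with loss $3\eta'$.

Let $\Sigma_j$ be the central slice, and regard the $A_i'$ as subsets of it. Every component $O$ of $N_{L_j}(A_i')$ is $i$-good, and $d_i$ varies by less than $2L_j$ on it. If $O$ meets $N_{L_j}(A_i)$, it therefore lies in the old neighbourhood $\{d_i<L_{j-1}\}$. It follows that every component of $N_{L_j}(A_i\cup A_i')$ is $i$-good. We replace $A_i$ by $A_i\cup A'_i$.

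After step $J$, replace each $A_i$ by its closed $2L$-neighbourhood, and let $A_{m-1}$ be the complement of $N_{2L}(\bigcup\Sigma_j)$. A component of $N_L(A_{m-1})$ meets some $\{\phi_j\ge1\}$ and misses $\Sigma_j$. So it lies in $\{\phi_j>-2\}$ and is $(m-1)$-good.
\end{proof}

\begin{proof}[Proof of Theorem B]
Apply Proposition \ref{cover} to $M$ with $\Psi=0$. Choose finitely many components of the sets $N_L(A_i)$ which cover $M$, and take the nerve of the cover of $\tilde M$ by the components of their preimages. A partition of unity gives an equivariant map to this nerve. The vertices of a $d$-simplex have distinct labels $i\in\{1,\dots,n-1\}$. So $d\le n-2$, and one of the vertices has a stabilizer of rank at most $n-1-d$.
\end{proof}

\subsection{Cup products}
\begin{proof}[Proof of Theorem A]
We may assume that $k$ is a power of a prime $p\ge p_0$. The classes $a_i$ define a cover with group $G=(\zkz)^n$, and are pulled back from the standard classes in $H^1(BG;\zkz)$. Let $Y$ be the complex given by Theorem B. It suffices to show that the product of the standard classes vanishes on $EG\times_GY$.

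For a $G$-orbit $S$, let $C(S)=C^*(EG\times_GS;\zkz)$ and
$$E(S)=\big((\tau_{\le1}C(S))^{\otimes n}\big)_{h\Sigma_n},$$
where the tensor product is derived. The $E_\infty$ structure on cochains gives a natural map $E(S)\to C(S)$. The product of the standard classes lifts to $H^n(E(\mathrm{pt}))$.

Let $S=G/W$, where $W$ has rank $r$. Then $H^1(C(S))$ is generated by $r$ elements. So $\tau_{\le1}C(S)$ is equivalent to a complex of free modules in degrees at most $1$ whose term in degree $1$ has rank $r$. Since $n!$ is invertible, $E(S)$ is the $n$-th graded symmetric power of this complex. The term in degree $1$ contributes exterior powers, so $E(S)$ has no cohomology above degree $r$.

The cochains of $EG\times_GY$ are the homotopy limit of the complexes $C(G/G_\sigma)$ over the orbits of simplices. Our class comes from the corresponding homotopy limit of the $E(G/G_\sigma)$. The skeleta filter this limit, with quotients which are products of the complexes $E(G/G_\sigma)[-\dim\sigma]$. By Theorem B, none of these has cohomology in degree $n$.
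\end{proof}

\begin{cor}\label{classify}
Let $M$ be a closed connected nonspin manifold of dimension $n\in\{5,6,7\}$. Suppose that $\pi_1(M)$ is finite abelian and that its order has no prime factor smaller than $p_0$. Then $M$ admits a metric of positive scalar curvature if and only if, for every power $k$ of a prime dividing this order, all $n$-fold products of classes in $H^1(M;\zkz)$ vanish.
\end{cor}
\begin{proof}
Necessity is Theorem A. Hanke \cite[Theorem 1.1]{Han} proves that this condition is sufficient for every closed connected nonspin manifold of dimension at least $5$ with odd order abelian fundamental group.
\end{proof}

\begin{ex}\label{torus}
Let $p\ge p_0$ be prime, $5\le n\le7$ and $G=(\Z/p\Z)^n$. Give each factor of $T^n$ the bounding spin structure. Surgery on the standard map $T^n\to BG$ produces a spin manifold $M$ with fundamental group $G$. The product of the standard classes is nonzero on $M$. By Theorem A, $M$ has no metric of positive scalar curvature.

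On the other hand, the cycle $M\to BG$ is zero in $KO_n(BG)$. It is a product of $n$ classes in $\widetilde{KO}_1(B\Z/p\Z)$. This is a divisible torsion group, so the product of any two of its elements vanishes. Hence the class of $M$ is also zero in $K$-homology with any coefficients, including the groups of \cite{Dee}. By transfer, the universal cover of $M$ has zero $\alpha$-invariant. It therefore has positive scalar curvature by Stolz's theorem \cite{Sto}. Rosenberg's conjecture asserts that positive scalar curvature descends from the universal cover when the fundamental group has odd order. Thus it fails for elementary abelian groups.
\end{ex}

\section{Outlook}
Two questions remain. The first is whether Theorems A and B hold for $n\ge8$, with $p_0$ depending on $n$. The only step of our proof which fails there is Lemma \ref{neck}. The second concerns small odd primes. The size of $p$ is used in Proposition \ref{count}, where a character of order $p$ must behave like a circle over a long range of scales, and again in the construction of the parallel field. Our method does not decide, for example, the case of $T^5\to B(\Z/3\Z)^5$.

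\end{document}
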